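\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\aA}{{\cal A}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\KK}{{\cal K}}
\newcommand{\sS}{{\cal S}}
\newcommand{\VV}{{\cal V}}
\newcommand{\PP}{{\mathsf P}}
\newcommand{\diver}{\mathop{\rm div}\nolimits}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Exact controllability of three-dimensional Euler and Navier--Stokes equations by a finite-dimensional force}
\author{Claude}
\date{Autonomous unpublished manuscript}
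\maketitle

\begin{abstract}
We study the Euler and Navier--Stokes equations on the 3D torus, driven by a force with values in a fixed finite-dimensional space. Such systems are known to be controllable approximately and in finite-dimensional projections. We prove that the projection can be removed. There is a finite-dimensional space of smooth vector fields such that, for any viscosity $\nu\ge0$, any Gevrey (in particular, any real-analytic) velocity field can be steered exactly to any other, in any time, by a smooth control. For the Euler equations it suffices that the Fourier coefficients of the two fields decay like $\exp(-\log^{12}|k|)$. No finite-dimensional space of smooth forces has this property for all infinitely smooth states.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The motion of an incompressible fluid on the torus $\T^3=\R^3/2\pi\Z^3$ is governed by the equations
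\begin{equation}\label{1}
\dot u+(u,\nabla)u-\nu\Delta u+\nabla p=\eta(t,x),\quad \diver u=0,\quad u(0)=u^0 .
\end{equation}
We allow both $\nu>0$ (the Navier--Stokes system) and $\nu=0$ (the Euler system). The force~$\eta$ is a control with values in a {\it finite-dimensional\/} space~$E$ of vector fields, so that only finitely many scalar functions of time are at our disposal. Given a time $T>0$ and a state~$u^1$, we ask for a control such that~\eqref{1} has a regular solution on~$[0,T]$ and
\begin{equation}\label{2}
u(T)=u^1 .
\end{equation}

Agrachev and Sarychev~\cite{AS05,AS06} discovered that, in the 2D case, a few Fourier modes suffice to achieve~\eqref{2} up to an arbitrarily small error, or exactly after projection to a finite-dimensional space. Both properties were established for the 3D Navier--Stokes system by Shirikyan~\cite{S06,S07} and for the 3D Euler system by Nersisyan~\cite{N10}. As regards~\eqref{2} itself, the known result is negative. Shirikyan~\cite{S08} showed by an entropy argument that the 2D Euler system is not exactly controllable in H\"older spaces by a finite-dimensional force. That argument does not apply to very regular states, and we prove that for them the answer is positive.

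\begin{mt}
There is a finite-dimensional space~$E$ of smooth divergence-free fields on~$\T^3$ with the following property. For any $\nu\ge0$, any $T>0$, and any divergence-free fields $u^0,u^1$ belonging to Gevrey classes of arbitrary order, there is $\eta\in C^\infty([0,T],E)$ for which problem~\eqref{1} has a smooth solution satisfying~\eqref{2}.
\end{mt}

The space~$E$ is explicit and is the same for all viscosities, times, and Gevrey orders. For $\nu>0$ the initial state may be any field in~$H^1$. For $\nu=0$ both states may be taken in a class much wider than the Gevrey ones. The theorem becomes false if ``Gevrey'' is replaced by~``$C^\infty$''. It concerns the torus without an additional given force, and it relies on specially designed profiles. We have not tried to minimise their number.

\smallskip
To satisfy infinitely many conditions, we correct the error in infinitely many stages that accumulate at one instant. With a force in low Fourier modes, frequency~$N$ is reached after about~$N$ nonlinear interactions, which is too expensive. We therefore use profiles that contain sparse sets of arbitrarily high frequencies, and we select these frequencies by moving the fluid as a whole relative to the profile. This creates the main difficulty: each use of a profile also excites its higher frequencies, and the resulting error exceeds what later stages can correct.

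For the Euler system, we overcome it by the following observation. If a profile depends on one coordinate only, and the fluid is swept across it at constant speed, then the regularity of the flow left behind is governed by the regularity of the control {\it in time}, and not by that of the profile. This makes it possible to run a Newton iteration which brings the fluid exactly to rest. Reversibility then gives~\eqref{2}. For the Navier--Stokes system, dissipation removes the high-frequency error, but the equation is irreversible and we must work near~$u^1$. We construct an approximate trajectory backwards from~$u^1$, together with small oscillations of the control chosen so that the linearised equation becomes cheap to stabilise. We then make the true solution converge to this trajectory.

\smallskip
Several ingredients have well-known origins. Linearisation along an auxiliary trajectory and the use of reversibility come from Coron's return method~\cite{C96}. The selection of frequencies is a moment problem in the spirit of~\cite{FR71}. Moving controls appear, for instance, in~\cite{MRR13}, and uniform translations of the fluid in~\cite{NR25}. The alternation of control and dissipation goes back to Lebeau and Robbiano~\cite{LR95}. Our preliminary approximate control follows~\cite{AS05,S06}, in the small-time form of~\cite{GHM18,N21}.

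Finally, we recall that exact controllability by {\it infinite-dimensional\/} localised or boundary controls is classical; see~\cite{C96,G00} for the Euler system and~\cite{CF96,FI99} for control of the Navier--Stokes system to trajectories. Analytic reachable states of one-dimensional heat equations are studied in~\cite{MRR16,LR20}. Later work on degenerate forcing of fluids, such as~\cite{PR19,R24,NR25}, concerns approximate controllability; see also~\cite{A14}.

\smallskip
Section~\ref{s1} collects some algebraic identities and a priori estimates. In Section~\ref{s2} we define~$E$ and state the results. The inviscid and viscous cases are treated in Sections~\ref{s3} and~\ref{s4}, which are independent of each other. The Appendix contains the proof of an energy inequality.

\medskip
{\bf Notation}. We write $e_1,e_2,e_3$ for the standard basis of~$\R^3$ and $\hat u(k)$ for the Fourier coefficients of~$u$. The norms in~$L^2$ (for the normalised measure) and in~$H^s$ are $\|\cdot\|$ and~$\|\cdot\|_s$.

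\smallskip\noindent
$H$ is the space of divergence-free $L^2$ fields, with arbitrary mean value, and $\Pi$ is the orthogonal projection onto~$H$.

\smallskip\noindent
$\PP_N$ is the projection to the modes $|k|\le N$, and $H_N=\PP_NH$.

\smallskip\noindent
$B(u)=\Pi\{(u,\nabla)u\}$ and $Q(u,v)=Q_uv=\Pi\{(u,\nabla)v+(v,\nabla)u\}$.

\smallskip\noindent
$|u|_\theta=\sum_ke^{\theta(|k|)}|\hat u(k)|$. This is an algebra norm if $\theta\ge0$ is increasing and subadditive. For a number $\gamma>0$, the symbol $|u|_\gamma$ refers to $\theta(r)=\gamma r$.

\smallskip\noindent
$\chi\in C_0^\infty(0,1)$ is a fixed non-negative function with integral~$1$.

\section{Preliminaries}\label{s1}

\subsection{Interaction with shear flows}
For $p\ne q$ and $l\in\Z$, set $a_l^{pq}=e^{ilx_p}e_q$. If $\beta\cdot k=0$, then
\begin{equation}\label{1.1}
Q(a_l^{pq},\beta e^{ikx})=i\,\Pi\bigl\{(k_q\beta+l\beta_pe_q)\,e^{i(k+le_p)x}\bigr\}.
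\end{equation}
In particular,
\begin{align}
Q(a_l^{pq},\beta e^{ikx})&=ik_q\,\beta e^{i(k+le_p)x}&&\mbox{if $\beta_p=0$},\label{1.2}\\
Q(k_1a_l^{32}-k_2a_l^{31},e_3e^{ikx})&=il\,(e_3\times k)\,e^{i(k+le_3)x}&&\mbox{if $k_3=0$}.\label{1.3}
\end{align}
Let $E_0$ be the $15$-dimensional space with the basis $e_q$, $e_q\cos x_p$, $e_q\sin x_p$, $p\ne q$.

\begin{lemma}\label{l1.1}
Let $\KK$ be a set of positive integers and let $\kappa_0\in\KK$. Suppose that every integer of modulus at most $N+\kappa_0$ is a sum of at most~$n$ elements of~$\pm\KK$. Then any field $\beta e^{ikx}$ with $0<|k|\le N$ and $\beta\cdot k=0$ is a linear combination of fields $Q_{a_1}\cdots Q_{a_l}a_1^{pq}$, where $l\le3n+1$ and each~$a_i$ is a shear $a^{p'q'}_{\pm\kappa}$ with $\kappa\in\KK$. The sum of the moduli of the coefficients is at most~$C|\beta|$.
\end{lemma}

\begin{proof}
We have $\beta=|k|^{-2}\sum_p(k\times\beta)_p\,(e_p\times k)$. By symmetry, it suffices to obtain $(e_3\times k)e^{ikx}$ for $k_1\ne0$, with coefficients of total size at most~$2|k|$. Start from $e_3e^{ix_2}$. Use~\eqref{1.2} with $(p,q)=(1,2)$ to move the wave vector to $(k_1,1,0)$, and then with $(p,q)=(2,1)$ to move it to $(k_1,k_2,0)$. Apply~\eqref{1.3} with $l=\kappa_0$. Finally, use~\eqref{1.2} with $(p,q)=(3,1)$ to reach~$k$. All the factors~$ik_q$ and~$il$ by which we divide have modulus at least~$1$.
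\end{proof}

\subsection{Estimates for derivatives of all orders}
Let $(m_n)$ be a non-decreasing log-convex sequence with $m_0=1$. Fix a direction~$p$ and a number $\vartheta\in\R$, and put $Z_p=\p_p-\vartheta\p_t$ and $Z_q=\p_q$ for $q\ne p$. For a smooth function $v(t,x)$ and $r>0$, set
\begin{equation}\label{1.4}
[v]_{r,\vartheta}(t)=\sum_{\alpha\in\Z_+^3}\frac{r^{|\alpha|}}{\alpha!\,m_{|\alpha|}}\,\|Z^\alpha v(t)\|_3 .
\end{equation}
For $\vartheta=0$ this is a norm of the field~$v(t)$, which we denote by~$[v(t)]_r$. The following lemma is proved in the Appendix.

\begin{lemma}\label{l1.2}
Let $v$ be a smooth divergence-free solution of $\dot v+B(v)=F$, and let $\aA(t,r,\vartheta)$ be the sum of the terms of~\eqref{1.4} with $|\alpha|\le n_*$. There is a constant~$C_0$, depending only on~$m_1$, such that the following holds whenever $C_0|\vartheta|\aA\le1$.
\begin{itemize}
\item[\bf(i)] $\p_t\aA\le C_0\aA(\aA+\p_r\aA)+C_0[F]_{r,\vartheta}$.
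\item[\bf(ii)] If $F$ vanishes near the time~$t$, then $|\p_\vartheta\aA|\le C_0\aA\,r\p_r\aA$.
\item[\bf(iii)] Let $\vartheta=0$, and let $-\nu\Delta v+Q(\xi,v)$ be added to the left-hand side of the equation, where $\nu\ge0$ and $\xi\in H$ is a trigonometric polynomial. Then~{\rm(i)} holds with the extra term $C_0([\xi]_r+[\nabla\xi]_r)(\aA+\p_r\aA)$.
\end{itemize}
\end{lemma}

We always use this lemma in the same way. We let~$r$ decrease fast enough to absorb the terms containing~$\p_r\aA$, and then let $n_*\to\infty$.

\subsection{Approximate controllability}
From now on we write the system as
\begin{equation}\label{1.5}
\dot u-\nu\Delta u+B(u)=\eta(t),\qquad u(0)=u^0 .
\end{equation}
We need the known approximate controllability in a stronger norm than usual.

\begin{proposition}\label{p1.3}
Let $\nu\ge0$, let $u^0\in H$ satisfy $[u^0]_2<\infty$, and let $u^*\in H$ be a trigonometric polynomial. For any $\e,T>0$ there are $T'\le T$ and $\eta\in C_0^\infty((0,T'),E_0)$ such that~\eqref{1.5} has a smooth solution with $[u(T')-u^*]_1<\e$.
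\end{proposition}

\begin{proof}
Call a trigonometric polynomial $\xi\in H$ {\it attainable\/} if, whenever $[u^0]_r<\infty$ and $r'<r$, controls of the above type make $[u(T')-u^0-\xi]_{r'}$ arbitrarily small in an arbitrarily short time~$T'$. A sum of attainable fields is attainable. Hence the fields all of whose real multiples are attainable form a vector space~$\VV$. Since $[u^0-\PP_Nu^0]_1\to0$ as $N\to\infty$, it suffices to show that~$\VV$ contains all trigonometric polynomials in~$H$.

Consider on $[0,\delta]$ the equation
$$
\dot w-\nu\Delta w+B(w)+\delta^{-1/2}\bigl(Q(\xi,w)-\nu\Delta\xi\bigr)=\delta^{-1}f(t/\delta),\qquad [w(0)]_r\le M,
$$
where $\xi$ and~$f$ are fixed trigonometric polynomials in~$x$. Lemma~\ref{l1.2} gives
$\p_t\aA\le C(\aA+\delta^{-1/2})(\aA+\p_r\aA)+C\delta^{-1}$.
Decreasing the radius at the rate $2C\delta^{-1/2}$, we see that for any $r''<r$ and small~$\delta$ the solution exists and $[w]_{r''}$ is bounded independently of~$\delta$. The equation then shows that $w(\delta)-w(0)-\int_0^1f\,dt$ is $O(\delta^{1/2})$ in~$L^2$. By interpolation it tends to zero in $[\cdot]_{r'}$ for $r'<r''$, uniformly in~$w(0)$.

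Taking $\xi=0$ and $f=\chi(t)\xi_0$ with $\xi_0\in E_0$, we obtain $E_0\subset\VV$. Now let $\xi\in\VV$. Add $\delta^{-1/2}\xi$ to the state approximately, let the system evolve freely for a time~$\delta$, and subtract $\delta^{-1/2}\xi$ approximately. During the free evolution, $w=u-\delta^{-1/2}\xi$ solves the above equation with $f=-B(\xi)$. Thus $-B(\xi)$ is attainable. If $a,\xi\in\VV$ and $B(a)=B(\xi)=0$, then $-B(a-c\xi)=cQ(a,\xi)$ for all real~$c$, so $Q(a,\xi)\in\VV$. The proof of Lemma~\ref{l1.1} with $\KK=\{1\}$ passes only through waves $\beta e^{ikx}$ with real~$\beta$, and~$B$ vanishes on their real and imaginary parts. Hence~$\VV$ contains all the modes.
\end{proof}

\section{Main results}\label{s2}

\subsection{The control space}\label{s2.1}
The first family of profiles is used for $\nu=0$. Set
$$
L_0=100,\quad L_{j+1}=L_j^{1.005},\quad \lambda_j=\lceil e^{L_j}\rceil,\quad
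\KK_j=\{\lambda_j\}\cup\{\lambda_j+2^i:1\le2^i\le\lambda_j\}.
$$
The sets $\KK_j\subset[\lambda_j,2\lambda_j]$ are disjoint. For $0\le l<250$, define
\begin{equation}\label{2.1}
g_l(y)=\sum_{j\equiv l\ ({\rm mod}\,250)}e^{-L_j^4}\sum_{\kappa\in\KK_j}\cos\kappa y ,
\end{equation}
and let $E_1$ be the span of the shear fields $g_l(x_p)e_q$, $p\ne q$.

The second family is used for $\nu>0$. Let $\omega(r)=\exp\bigl((\log_2r)^{2/3}\bigr)$ for $r\ge2$ and $\omega(r)=er/2$ for $0\le r\le2$. The function~$\omega$ increases and $\omega(r)/r$ does not, so $\omega$ and~$\sqrt\omega$ are subadditive. Put $n_i=\lceil\exp(i^{2/3}/10)\rceil$ and
$$
S=\{0\}\cup\bigl\{\pm\lfloor2^i(1+n/n_i)\rfloor:\ i\ge0,\ 0\le n<n_i\bigr\}\subset\Z .
$$
Let $E_2$ be the span of the nine fields
\begin{equation}\label{2.2}
a^{pq}=\sum_{i\ge0}e^{-4\omega(2^i)}\cos(2^ix_p)\,e_q,\qquad
b^p=\sum_{k\in S^3}e^{-2\sqrt{\omega(|k|)}}(e_p\times k)\sin kx .
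\end{equation}
All these fields are infinitely smooth and divergence-free. We set $E=E_0+E_1+E_2$, so that $\dim E\le1524$.

\subsection{Exact controllability}
Let $\GG$ be the set of Gevrey fields, that is, of those $u\in H$ for which $|\hat u(k)|\le C\exp(-|k|^\alpha)$ with some $C,\alpha>0$. Let $\sS\supset\GG$ be the set of $u\in H$ such that
$$
|\hat u(k)|\le C\exp\bigl(-\log^{12}(1+|k|)\bigr)\quad\mbox{for some $C>0$}.
$$

\begin{theorem}\label{t2.1}
Let $\nu=0$. For any $T>0$ and $u^0,u^1\in\sS$ there is $\eta\in C^\infty([0,T],E_0+E_1)$ such that~\eqref{1.5} has a solution $u\in C^\infty([0,T]\times\T^3)$ with $u(T)=u^1$.
\end{theorem}

\begin{theorem}\label{t2.2}
Let $\nu>0$. For any $T>0$, $u^0\in H\cap H^1$, and $u^1\in\GG$ there is $\eta\in C^\infty([0,T],E_0+E_2)$ such that~\eqref{1.5} has a strong solution on~$[0,T]$, smooth for $t>0$, with $u(T)=u^1$.
\end{theorem}

These two results imply the Main Theorem. Since $\GG$ is a dense subspace of~$H$, every bounded projection of finite rank maps~$\GG$ onto its whole range. Thus exact controllability in projections, in the sense of~\cite{S07}, follows for our space~$E$. The controls that we construct vanish to infinite order at $t=0$ and $t=T$. They can therefore be concatenated, and we obtain the following result.

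\begin{corollary}
Let $\nu\ge0$, $0\le t_1<\dots<t_n<T$, and $u^1,\dots,u^n\in\GG$. There is a smooth $T$-periodic $E$-valued force for which the equation has a smooth $T$-periodic solution with $u(t_i)=u^i$ for all~$i$.
\end{corollary}

\subsection{Limits of exact controllability}
Some quantitative smoothness of the target is necessary.

\begin{proposition}
Let $\nu\ge0$, let $u^0\in H\cap C^\infty$, and let $E'\subset H\cap C^\infty$ be any finite-dimensional space. The states $u(T)$, where $T>0$, $\eta\in L^1([0,T],E')$, and $u\in C([0,T],H^3)$ solves~\eqref{1.5}, form a meagre subset of the Fr\'echet space $H\cap C^\infty$.
\end{proposition}

\begin{proof}
For $s\ge3$ we have $\frac d{dt}\|u\|_s\le C_s\|u\|_3\|u\|_s+\|\eta\|_s$. Hence the states for which $T$, $\|\eta\|_{L^1}$, and $\sup_t\|u\|_3$ do not exceed~$n$ form a set bounded in every~$H^s$. This set is relatively compact in~$C^\infty$, and so it is nowhere dense.
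\end{proof}

Gevrey regularity of a given order also persists as long as the solution is smooth (cf.~\cite{KV09}). For this reason~$E$ cannot be replaced in our theorems by a space of trigonometric polynomials.

\section{Proof of Theorem~\ref{t2.1}}\label{s3}

\subsection{Scheme of the proof}
In this section, $m_n=\exp(n^{1.1})$. If $u\in\sS$, then $\|u\|_n\le C\exp(Cn^{12/11})$. Since $12/11<1.1$, it follows that $[u]_r<\infty$ for all~$r$. We say that a field $u\in H$ is {\it $j$-small\/} if
\begin{equation}\label{3.1}
\|u\|\le\exp(-2L_j^9)\quad\mbox{and}\quad[u]_{r}\le1\ \mbox{ for $r=\lambda_j^{-1/2}$}.
\end{equation}

\begin{proposition}\label{p3.1}
If $j$ is large enough, then any $j$-small field can be steered to a $(j+1)$-small field in a time at most~$1/\lambda_j$, along a smooth solution with $\|u\|_3\le1$. The control is smooth, takes values in $E_0+E_1$, and vanishes near the endpoints. For each~$n$, its $C^n$ norm tends to zero as $j\to\infty$, uniformly in the initial field.
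\end{proposition}

Let us deduce Theorem~\ref{t2.1}. Choose a large~$j_0$ with $\sum_{j\ge j_0}\lambda_j^{-1}<T/4$. By Proposition~\ref{p1.3}, we can steer~$u^0$ to a $j_0$-small field in a time at most~$T/4$. We then apply Proposition~\ref{p3.1} for $j=j_0,j_0+1,\dots$. These stages accumulate at a time $T_*<T/2$, and the control, extended by zero, is infinitely smooth. The solution is bounded in~$H^3$, so it remains smooth up to~$T_*$, and $u(T_*)=0$ by~\eqref{3.1}. In the same way we bring~$-u^1$ to rest. Finally, if $(u(t),\eta(t))$ solves the Euler system, then so does $(-u(T-t),\eta(T-t))$. This gives a control on $[T/2,T]$ that takes~$0$ to~$u^1$.

\smallskip
To prove Proposition~\ref{p3.1}, fix a large~$j$ and write
$$
L=L_j,\qquad\lambda=\lambda_j,\qquad h=\lambda^{-8},\qquad s=\exp(-L^{1.002}).
$$
Constants denoted by~$C$ do not depend on~$j$. Let~$g$ be the function~\eqref{2.1} that contains the frequencies~$\KK_j$, and let $g^\flat=\PP_{2\lambda}g$. Then~$g^\flat$ has at most~$CL$ frequencies. Since $L_{j+250}\ge L^{3.4}$, we have
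\begin{equation}\label{3.2}
\|g-g^\flat\|\le\exp(-L^{12}).
\end{equation}

We use the constant fields in~$E_0$ to translate the fluid. The function $u(t,x)=\dot X(t)+v(t,x-X(t))$ solves the Euler system with the force $\ddot X+\eta$ if and only if
\begin{equation}\label{3.3}
\dot v+B(v)=F,\qquad F(t,x)=\eta(t,x+X(t)).
\end{equation}
Fix $y_0\in C_0^\infty(0,1)$ with $y_0(t)=t-\frac12$ on $[\frac14,\frac34]$, and set $y(t)=sh\,y_0(t/h)$. A {\it programme\/} is a finite succession of operations of duration~$h$, each of one of the following two types. Time is counted from the beginning of the operation.
\begin{itemize}
\item {\it Kick}. Here $X=0$ and $\eta=c\,h^{-1}\chi(t/h)\xi$, where $\xi$ is a basis vector of~$E_0$ and $|c|\le e^{-L^4}$.
\item {\it Pulse}. Here $X=y(t)e_p$ or $X=y(h-t)e_p$, and $\eta=\alpha(t)g(x_p)e_q$ with $p\ne q$. The function~$\alpha$ is supported in $[h/4,3h/4]$ and satisfies
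\begin{equation}\label{3.4}
|\alpha^{(n)}(t)|\le e^{-L^4}(C/h)^n(n!)^2,\quad n\ge0.
\end{equation}
\end{itemize}
The functions $u$ and~$v$ coincide at the endpoints of each operation. Both~$s$ and~$e^{-L^4}$ tend to zero faster than any power of~$h$, so the controls generated by programmes have the bounds required in Proposition~\ref{p3.1}. By the {\it truncated system\/} we mean~\eqref{3.3} with~$g$ replaced by~$g^\flat$.

\begin{proposition}\label{p3.2}
{\bf(Newton step)} Let $L^5\le\gamma\lambda\le L^6$, $L^9\le A\le L^{10}$, and $|v^0|_\gamma\le e^{-A}$. There is a programme of at most $\lambda^7/L$ operations that steers the truncated system from~$v^0$ to a field~$v^1$ with $|v^1|_{\gamma/1000}\le e^{-3A/2}$. The solution satisfies $\|\nabla v\|_{L^\infty}\le1$.
\end{proposition}

\begin{proposition}\label{p3.3}
{\bf(sweeping principle)} Let $[v(0)]_{s^4}\le2\lambda s^8$. For any programme of at most~$\lambda^7$ operations, Eq.~\eqref{3.3} has a smooth solution with $\|v\|_3\le s^7$, and its final value~$v^1$ satisfies $[v^1]_{s^4/2}\le1$.
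\end{proposition}

Note that $[g]_r=\infty$ for every $r>0$. Thus, in Proposition~\ref{p3.3}, the final state is more regular than the force that produced it.

\begin{proof}[Proof of Proposition~\ref{p3.1}]
Let $u$ be $j$-small. Then $\|\p_p^nu\|_3\le n!\,m_n\lambda^{n/2}$, whence
$$
\|u-\PP_\lambda u\|_4\le C\lambda\,n!\,m_n(2\lambda^{-1/2})^n,\qquad n\ge1.
$$
For $n=\lfloor(L/4)^{10}\rfloor$, the right-hand side is at most $e^{-nL/5}\le e^{-L^{10}}$. Hence $\|u\|_4\le e^{-L^9}$. Separating the terms with $|\alpha|\le1$ in~\eqref{1.4}, we get
$$
[u]_{s^4}\le C\|u\|_4+(s^4\lambda^{1/2})^2\le2\lambda s^8 .
$$

The field $\PP_\lambda u$ satisfies the hypotheses of Proposition~\ref{p3.2} with $\gamma\lambda=L^6$ and $A=L^9$. We can apply that proposition $\lfloor\log_{1000}L\rfloor+1$ times in succession. Since $\log_{1000}\frac32>0.05$, we obtain a programme of at most~$\lambda^7$ operations that steers the truncated system from~$\PP_\lambda u$ to a field of $L^2$ norm at most $\exp(-L^{9.05})$. Its duration is at most~$1/\lambda$.

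Now apply the same programme to the true system with the initial state~$u$. By Proposition~\ref{p3.3}, the solution exists. Its final value~$v^1$ satisfies the second condition in~\eqref{3.1} with the index $j+1$, because $s^4/2\ge\lambda_{j+1}^{-1/2}$. The $L^2$ estimate for the difference of the two solutions, together with~\eqref{3.2}, gives
$$
\|v^1\|\le\exp(-L^{9.05})+C\exp(-L^{10})\le\exp(-2L^{9.045})=\exp(-2L_{j+1}^9).\qedhere
$$
\end{proof}

\subsection{Newton step: proof of Proposition~\ref{p3.2}}
We use the following estimate of Cauchy--Kovalevskaya type. Consider, on a time interval of length at most~$1$, the equation
\begin{equation}\label{3.5}
\dot w+Q(\zeta,w)+\theta B(w)=f,\qquad\theta\in\{0,1\}.
\end{equation}
Let $\sigma\le1$ and $D=|w(0)|_\sigma+\int|f|_\sigma dt$. There is an absolute constant $c>0$ such that, if $|\zeta|_\sigma+|\nabla\zeta|_\sigma+\theta D\le c\sigma$, then the solution exists and
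\begin{equation}\label{3.6}
|w(t)|_{\sigma/2}\le CD .
\end{equation}
Indeed, when we differentiate $|w(t)|_{\sigma(1-t/2)}$ for Galerkin approximations, the decrease of the radius absorbs all the terms containing~$\nabla w$. For $\theta=0$ the field~$\zeta$ may be complex, and~$w$ depends holomorphically on it.

\smallskip
{\it Step 1: pulses that select one frequency}. Let $\kappa\in\KK_j$ and $\phi\in\R$. We construct a function~$\alpha$ such that the shear flow
$$
\zeta(t)=\int_0^t\alpha(\tau)\,g^\flat(x_p+y(\tau))\,e_q\,d\tau
$$
satisfies
\begin{equation}\label{3.7}
\zeta(h)=0,\qquad\int_0^h\zeta\,dt=a:=\cos(\kappa x_p+\phi)\,e_q .
\end{equation}
Put $\ell=sh/4$ and seek $\alpha(t)=s\mu(s(t-h/2))$ with~$\mu$ supported in $[-\ell,\ell]$. Let $M(k)=\int\mu(z)e^{ikz}dz$. Relations~\eqref{3.7} hold if~$M$ vanishes at all the frequencies of~$g^\flat$, its derivative vanishes at all of them except~$\pm\kappa$, and $M'(\kappa)=-is\,e^{i\phi}e^{L^4}$.

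Fix an even function $\psi\ge0$ with integral~$1$ and support in $[-1,1]$ such that $|\psi^{(n)}|\le C^{n+1}(n!)^2$. Set $\mu=P(i\p_z)\bigl(\ell^{-1}\psi(z/\ell)\bigr)$ with
$$
P(k)=(c_0+ic_1k)(k^2-\kappa^2)\prod_{\kappa'}(k^2-\kappa'^2)^2,
$$
where~$\kappa'$ runs over the other positive frequencies of~$g^\flat$. Then $M(k)=P(k)\int\psi(z)\cos(\ell kz)\,dz$. For $k=\kappa$, the integral is at least~$\frac12$ and the product over~$\kappa'$ is a positive integer. So the required value of~$M'(\kappa)$ is obtained with real numbers $|c_0|,|c_1|\le e^{L^4}$, and~$\mu$ is real. Since $\deg P\le CL$ and $\log(\lambda/\ell)\le2L^{1.002}$, we have
\begin{equation}\label{3.8}
|\alpha^{(n)}(t)|\le e^{2L^4}(C/h)^n(n!)^2,\quad n\ge0 .
\end{equation}

Set
$$
\sigma=\gamma/125,\qquad\delta=e^{-3\sigma\lambda},\qquad N=A/\gamma .
$$
As $\sigma\lambda\ge L^5/125$, it follows from~\eqref{3.8} that for $|z|\le2$ the function $z\delta\alpha$ satisfies~\eqref{3.4}, and
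\begin{equation}\label{3.9}
|z\delta\zeta|_\sigma+|z\delta\nabla\zeta|_\sigma\le e^{-L^4}.
\end{equation}
Let $G_a(z)$ be the propagator over $[0,h]$ of the equation $\dot w+Q(z\delta\zeta,w)=0$. By~\eqref{3.7},
\begin{equation}\label{3.10}
G_a(0)=I,\qquad G_a'(0)=-\delta Q_a .
\end{equation}
Since $B(\zeta)=0$, for real~$z$ the field $z\delta\zeta$ is the exact response of the truncated system, initially at rest, to a pulse. The reversed pulse, given by $y(h-t)$ and $z\delta\alpha(h-t)$, produces the flow $-z\delta\zeta(h-t)$. Its propagator is $G_a(z)^{-1}$.

\smallskip
{\it Step 2: representation of the initial state}. Every integer of modulus at most $N+\lambda$ is a sum of at most $N/\lambda+2\log_2\lambda+3$ elements of~$\pm\KK_j$. To see this, divide it by~$\lambda$, expand the remainder in base~$2$, and write $2^i=(\lambda+2^i)-\lambda$. Put $n=3N/\lambda+10L$. By Lemma~\ref{l1.1}, after separating real and imaginary parts, the field $-\PP_Nv^0$ is a real linear combination of fields
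$$
Q_{a_1}\cdots Q_{a_l}\xi,\qquad0\le l\le n,
$$
with coefficients of total size at most $C2^ne^{-A}$. Here the~$a_i$ are as in~\eqref{3.7}, and~$\xi$ is a basis vector of~$E_0$.

With each of these fields we associate the function
\begin{equation}\label{3.11}
\Phi(z)=G_{a_1}(z_1)\cdots G_{a_l}(z_l)\,\xi .
\end{equation}
By~\eqref{3.6} and~\eqref{3.9}, it is holomorphic and satisfies $|\Phi(z)|_{\sigma/2}\le C$ for $|z_i|\le2$. Hence it differs on $[-1,1]^l$ from its Taylor polynomial of degree~$\lambda$ by at most~$C2^{-\lambda}$. By~\eqref{3.10}, $\p_{z_1}\cdots\p_{z_l}\Phi(0)=(-\delta)^lQ_{a_1}\cdots Q_{a_l}\xi$.

Bernstein's inequality states that $|P'(0)|\le\lambda\sup_{[-1,1]}|P|$ for polynomials of degree at most~$\lambda$. So the functional $P\mapsto P'(0)$ is represented by a finitely supported measure on $[-1,1]$ of total variation at most~$\lambda$. Using this measure in each variable, we obtain
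$$
\Bigl|\PP_Nv^0+\sum_ic_i\Phi_i\Bigr|_{\sigma/2}\le C2^{-\lambda}\sum_i|c_i|,
$$
where each~$\Phi_i$ is a value of a function~\eqref{3.11} at a point of $[-1,1]^l$. Moreover,
\begin{equation}\label{3.12}
\sum_i|c_i|\le Ce^{-A}(2\lambda/\delta)^n\le C\exp(-A+12\sigma N+40\sigma\lambda L)\le e^{-0.9A},
\end{equation}
since $2\lambda/\delta\le e^{4\sigma\lambda}$, $12\sigma N=0.096A$, and $\sigma\lambda L\le L^7$.

This sum may have too many terms. We apply Carath\'eodory's theorem to its projection to the space~$H_{\lambda^2}$. This leaves at most~$C\lambda^6$ terms, preserves the projection, and does not increase $\sum|c_i|$. Since $|\Phi_i-\PP_{\lambda^2}\Phi_i|_{\sigma/4}\le2^{-\lambda}$ and $|v^0-\PP_Nv^0|_\sigma\le e^{-A-(\gamma-\sigma)N}$, the new coefficients satisfy~\eqref{3.12} and
\begin{equation}\label{3.13}
\Bigl|v^0+\sum_ic_i\Phi_i\Bigr|_{\sigma/4}\le e^{-1.9A}.
\end{equation}

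\smallskip
{\it Step 3: the programme}. Write $\Phi_i=G\xi$, where~$G$ is the product in~\eqref{3.11}. For each~$i$ in turn, we perform the reversed pulses with total propagator~$G^{-1}$, then the kick~$c_i\xi$, and then the pulses with total propagator~$G$. Since $n\le4L^5$, there are at most $\lambda^7/L$ operations in all.

Let~$\zeta$ now denote the concatenation of the shear flows produced by the pulses, and let~$f$ be the force of the kicks. The solution of the truncated system is $\zeta+w$, where~$w$ solves~\eqref{3.5} with $\theta=1$ and $w(0)=v^0$. Let~$w'$ solve the same problem with $\theta=0$. By construction, the $i$-th block adds exactly~$c_i\Phi_i$ to~$w'$. So the final value of~$w'$ is the field estimated in~\eqref{3.13}.

By~\eqref{3.6}, \eqref{3.9}, and~\eqref{3.12}, $w$ exists and $|w|_{\sigma/2}\le Ce^{-0.9A}$. This gives the Lipschitz bound and the inequality $|B(w)|_{\sigma/4}\le C\lambda e^{-1.8A}$. Applying~\eqref{3.6} to the linear equation for $w-w'$, we get $|w-w'|_{\sigma/8}\le C\lambda e^{-1.8A}$. Since $\sigma/8=\gamma/1000$ and~$\zeta$ vanishes at the final time, the proof is complete.

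\subsection{Sweeping principle: proof of Proposition~\ref{p3.3}}
The initial state and the force are small in~$H^3$, so a smooth solution exists throughout the programme. Consider one operation. For a kick, set $\vartheta_*=0$. For a pulse, $\dot X_p$ equals~$s$ or~$-s$ on the support of~$\alpha$, and we take for~$\vartheta_*$ the reciprocal of this value. On that support the field $Z_p=\p_p-\vartheta_*\p_t$ annihilates $g(x_p+X_p(t))$, so that
$$
Z_p^nF=(-\vartheta_*)^n\alpha^{(n)}(t)\,g(x_p+X_p(t))\,e_q .
$$
The other two fields annihilate~$F$. Thus no derivatives of~$g$ of order higher than three enter $[F]_{r,\vartheta_*}$. For $r\le s^4$, inequality~\eqref{3.4} gives
$$
[F]_{r,\vartheta_*}\le Ce^{-L^4}\sum_{n\ge0}\Bigl(\frac{Cr}{sh}\Bigr)^n\frac{n!}{m_n}\le Ce^{-L^4}.
$$
The same bound is obvious for a kick.

As long as $s^4/2\le r\le s^4$, $|\vartheta|\le1/s$, and $\aA\le s^7$, Lemma~\ref{l1.2} yields
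$$
\p_t\aA\le s\aA+s^2\,r\p_r\aA+C[F]_{r,\vartheta},\qquad
|\p_\vartheta\aA|\le s^3\,r\p_r\aA\ \mbox{ at $t=0$ and $t=h$}.
$$
We follow~$\aA$ along three segments in the $(t,\vartheta)$ plane:
$$
(0,0)\to(0,\vartheta_*)\to(h,\vartheta_*)\to(h,0).
$$
On each of them, we absorb the term $r\p_r\aA$ by decreasing $\log r$ by at most~$s^2$. Letting $n_*\to\infty$, we obtain
$$
[v(h)]_{r\exp(-3s^2)}\le e^{s}\bigl([v(0)]_r+Ce^{-L^4}\bigr).
$$
We iterate this estimate at most~$\lambda^7$ times, starting from $r=s^4$. Since $s\lambda^7\to0$, the radius stays above~$s^4/2$ and~$\aA$ stays below $4\lambda s^8<s^7$. By continuity, this justifies the use of the above inequalities and proves the proposition.

\section{Proof of Theorem~\ref{t2.2}}\label{s4}

\subsection{Scheme of the proof}\label{s4.1}
It suffices to reach~$u^1$ in {\it some\/} time not exceeding a given bound. Indeed, we can then bring the fluid to rest, wait, and go from rest to~$u^1$. A strong solution with $\eta=0$ is analytic for small $t>0$ (see~\cite{FT89}), so we may assume that~$u^0$ is analytic. In this section $m_n=n!$, and hence $|u|_{\sqrt\omega}\le C[u]_1$.

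Put $M=|u^1|_{3\omega}+1$; this number is finite because $u^1\in\GG$. Constants may depend on~$\nu$ and~$M$. The control acts in stages $J_j=[t_j,t_{j+1}]$, $j\ge j_0$, where~$j_0$ is large. The parameters of stage~$j$ are
$$
N=2^j,\quad\omega_j=\omega(N)=e^{j^{2/3}},\quad t_{j+1}-t_j=\frac{\omega_j}{j^2N^2},\quad\Lambda=\frac{\omega_j}{j^{1/4}},\quad K=jN,\quad R=N^3 .
$$
Note that $\omega_{j+1}\le\omega_j+\Lambda$, and that the total duration tends to zero as $j_0\to\infty$.

Let $\mathfrak A$ be the set of the fields~$e_p$ and~$a^{pq}$, and let $\mathfrak B$ be the set of the fields~$e_p$ and~$b^p$; see~\eqref{2.2}. A {\it modulation\/} on~$J_j$ is a finite sum~$\zeta$ of functions
\begin{equation}\label{4.1}
z\,\chi\bigl((t-\tau)/h\bigr)\,a,\qquad a\in\mathfrak A,\quad|z|\le2^{-j^2},\quad\tfrac12N^{-30}\le h\le N^{-30},
\end{equation}
with disjoint intervals $(\tau,\tau+h)\subset J_j$. Every $C^n$ norm of a modulation tends to zero as $j\to\infty$. Given~$\zeta$ and a final value $\bar u(t_{j+1})\in H_N$, we define the {\it reference trajectory\/} $\bar u:J_j\to H_N$ by solving backwards the ordinary differential equation
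\begin{equation}\label{4.2}
\dot{\bar u}-\nu\Delta\bar u+\PP_NB(\bar u)=\PP_N\dot\zeta .
\end{equation}

Fix a last stage $j_1\ge j_0$, and take $\PP_{2^{j_1}}u^1$ as the final value there. At each earlier stage, take as the final value the projection~$\PP_N$ of the initial value of the next stage. We claim that, for any choice of the modulations,
\begin{equation}\label{4.3}
|\bar u(t)|_{2\omega}\le M .
\end{equation}
Indeed, let $v=\bar u-\PP_N\zeta$. For $|k|\le N$ we have $|k|^2\le N^2\omega(|k|)/\omega_j$. In reversed time, let~$\sigma$ decrease from the value~$3$ at the rate $\nu N^2/\omega_j$. This absorbs the term $\nu\Delta v$, and $|v|_{\sigma\omega}$ grows at a rate at most $CN(1+|v|_{\sigma\omega})^2$. The total decrease of~$\sigma$ is at most $\nu\sum_{j\ge j_0}j^{-2}\le1$, and $\sum_{j\ge j_0}2^j(t_{j+1}-t_j)$ is small. This proves~\eqref{4.3}.

\begin{proposition}\label{p4.1}
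{\bf(linear stabilisation)} Let $j$ be large, and let $\bar u(t_{j+1})$ be any final value arising in this construction. There is a modulation on~$J_j$ with the following property. For any $\rho(t_j)\in H_R$ there is a smooth control~$\eta'$ with values in the span of~$\mathfrak B$ such that the solution of
\begin{equation}\label{4.4}
\dot\rho-\nu\Delta\rho+\PP_RQ(\bar u,\rho)=\PP_R\eta'
\end{equation}
satisfies $\|\rho(t_{j+1})\|\le Ce^{-2\Lambda}\|\rho(t_j)\|$, and
$$
\|\eta'\|_{L^1}\le e^{4\Lambda}\|\rho(t_j)\|,\qquad\|\eta'\|_{C^n}\le C_ne^{10(n+1)\Lambda}\|\rho(t_j)\|.
$$
Both $\zeta$ and~$\eta'$ vanish within distance~$N^{-8}$ of the endpoints of~$J_j$.
\end{proposition}

Let us derive Theorem~\ref{t2.2} from this result.

\smallskip
{\it Step 1: tracking}. Choose the modulations by Proposition~\ref{p4.1}, for $j=j_1,j_1-1,\dots,j_0$. Let $d_j=\|u(t_j)-\bar u(t_j)\|$, where~$u$ is the true solution and~$\bar u$ refers to stage~$j$. Suppose that
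\begin{equation}\label{4.5}
|u(t_{j_0})-\bar u(t_{j_0})|_{\sqrt\omega}\le e^{-\omega_{j_0}}.
\end{equation}
On~$J_j$ we apply the control $\eta=\dot\zeta+\eta'$, where~$\eta'$ corresponds to the initial value of $\rho=\PP_Ru-\bar u$. We prove by induction that $d_j\le e^{-\omega_j}$.

As long as this inequality holds, we have $|\eta|_{\sqrt\omega}\le1$. Since $|\nabla u|_{\sqrt\omega}^2\le|u|_{\sqrt\omega}|\Delta u|_{\sqrt\omega}$, Eq.~\eqref{1.5} gives $\frac d{dt}|u|_{\sqrt\omega}\le C|u|_{\sqrt\omega}^3+1$. The total duration is small, so the solution exists and $|u|_{\sqrt\omega}\le M+2$. The function~$\rho$ satisfies~\eqref{4.4} with the additional right-hand side
$$
-\PP_RB(\rho)+(\PP_R-\PP_N)\bigl(\dot\zeta-B(\bar u)\bigr)+\PP_R\bigl(B(\PP_Ru)-B(u)\bigr).
$$
The $L^2$ norms of these three terms are at most $CR^3\|\rho\|^2$, $CNe^{-2\omega_j}$, and $CRe^{-\sqrt{\omega(R)}}$, and we have $\sqrt{\omega(R)}\ge\omega_j^{1.04}$. The tail $u-\PP_Ru$ and the jump of~$\bar u$ at~$t_{j+1}$ are also $O(e^{-2\omega_j})$. By~\eqref{4.3}, the forward propagators of~\eqref{4.4} are bounded in~$L^2$. Duhamel's formula and a continuity argument now give $\|\rho\|\le Ce^{4\Lambda-\omega_j}$ on~$J_j$ and
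$$
d_{j+1}\le Ce^{-2\Lambda-\omega_j}+e^{9\Lambda-2\omega_j}\le e^{-\omega_j-\Lambda}\le e^{-\omega_{j+1}}.
$$
At the last stage, the same estimate shows that $\|u(t_{j_1+1})-u^1\|\le e^{-\omega_{j_1}}$. Since $\Lambda=o(\omega_j)$, each $C^n$ norm of~$\eta$ on~$J_j$ tends to zero as $j\to\infty$, uniformly in~$j_1$.

\smallskip
{\it Step 2: passage to the limit}. The points $\bar u(t_{j_0})$ depend on~$j_1$ and lie in a bounded subset of the finite-dimensional space~$H_{2^{j_0}}$. Let~$u^*$ be a limit point as $j_1\to\infty$. By Proposition~\ref{p1.3}, we can steer~$u^0$ in a short time so close to~$u^*$ that~\eqref{4.5} holds for infinitely many~$j_1$. We take that time as~$t_{j_0}$. The corresponding controls, extended by zero, are bounded in every~$C^n$. A subsequence converges to a smooth control that is flat at $t_\infty=\lim t_j$. The solutions are bounded in $|\cdot|_{\sqrt\omega}$ and converge uniformly in~$L^2$ to a smooth solution, which satisfies $u(t_\infty)=u^1$. This proves Theorem~\ref{t2.2}.

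\subsection{Generation of Fourier modes}
For $a\in\mathfrak A$, let $T_a=\PP_RQ(\PP_Na,\cdot)$, acting on~$H_R$. A {\it word\/} of length $n\ge0$ is a field $T_{a_1}\cdots T_{a_n}\PP_Rb$ with $a_i\in\mathfrak A$ and $b\in\mathfrak B$.

\begin{lemma}\label{l4.2}
Every field $\beta e^{ikx}$ with $|k|\le K$, $|\beta|=1$, and $\beta\cdot k=0$ is a linear combination of words of length at most~$\sqrt{\omega_j}$, with coefficients of total size at most~$e^{\Lambda/2}$.
\end{lemma}

\begin{proof}
Constant fields belong to~$\mathfrak B$, so we assume that $k\ne0$. We first isolate single modes of the profiles.

We have $T_{e_p}=\p_p$, and $S\cap[-R,R]$ has at most~$\omega_j^{1/4}$ points. Applying to~$\PP_Rb^p$ a product of Lagrange interpolation polynomials in $\p_1,\p_2,\p_3$, we isolate any one of its modes. The vectors $e_p\times k^0$ span the plane orthogonal to~$k^0$. Thus every unit mode with wave vector $k^0\in S^3$, $0<|k^0|\le2K$, is a combination of words of length at most~$3\omega_j^{1/4}$. The total size of the coefficients is at most
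$$
\exp\bigl(Cj\omega_j^{1/4}+2\sqrt{\omega(2K)}\bigr)=e^{o(\Lambda)}.
$$

Next, $[\p_p,\PP_RQ_a]=\PP_RQ_{\p_pa}$, and $\PP_Na^{pq}$ has $2j+2$ frequencies. Interpolating again, we express $\PP_RQ(a_l^{pq},\cdot)$, where $|l|=2^i\le N$, as a combination of products of at most $2j+2$ operators~$T_a$. The coefficients have total size at most $\exp(4\omega(|l|)+Cj^2)$.

Suppose that $k_q\ne0$ and $|l|<|k|\le2K$. Then~\eqref{1.1} defines an invertible map from the plane orthogonal to~$k$ onto the plane orthogonal to $k+le_p$, and the inverse has norm at most~$N^C$. Indeed, the map is triangular. By~\eqref{1.2}, it multiplies the vectors with $\beta_p=0$ by~$ik_q$, and a direct computation shows that it multiplies the component~$\beta_p$ by
$$
ik_q\,\frac{|k|^2-l^2}{|k+le_p|^2}.
$$

Now let $|k|\le K+1$, and let~$k$ have at least two non-zero coordinates. Round each coordinate towards zero to an element $k_p^0\in S$. By the definition of~$S$, the vector~$k^0$ has the same zero coordinates as~$k$, and
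$$
|k_p-k_p^0|<|k^0|,\qquad|k_p-k_p^0|\le2^{\,j-j^{2/3}/10}.
$$
Expanding these differences in base~$2$, we go from~$k^0$ to~$k$ in at most~$3j$ invertible steps. Each of them has $\omega(|l|)\le\omega_j\exp(-j^{1/3}/15)$. Together they add $O(j^2)$ to the length and multiply the coefficients by~$e^{o(\Lambda)}$.

A wave vector on an axis requires one more step. For instance, by~\eqref{1.2}, $Q(a_{-1}^{21},e_3e^{i(k_1x_1+x_2)})=ik_1e_3e^{ik_1x_1}$.
\end{proof}

\subsection{Linear stabilisation: proof of Proposition~\ref{p4.1}}
Consider in~$H_R$ the equation adjoint to~\eqref{4.4}:
\begin{equation}\label{4.6}
-\dot\varphi-\nu\Delta\varphi=\PP_R\Pi\bigl\{(\nabla\varphi+\nabla\varphi^T)\,\bar u\bigr\}.
\end{equation}
Both $\bar u$ and~$\varphi$ evolve backwards. We can therefore choose the modulation step by step in reversed time without changing what has already been constructed. The operator in~\eqref{4.6} has norm $O(N^6)$. Hence, on intervals of length~$N^{-7}$, its propagators have norm at most~$2$.

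\smallskip
{\it Step 1: observing one solution}. Suppose that $\|\varphi(t)\|\le2$ and $\|\PP_K\varphi(t)\|\ge e^{-2\Lambda}$ at a time~$t$ at which $\zeta(t)=0$. We claim that the modulation can be continued to an interval $[\theta,t]$ of length at most~$N^{-29}$ so that
\begin{equation}\label{4.7}
|(\varphi(\theta),b)|\ge e^{-5\Lambda}\quad\mbox{for some $b\in\mathfrak B$}.
\end{equation}

By Lemma~\ref{l4.2}, there is a word $W=T_{a_1}\cdots T_{a_n}\PP_Rb$ with $n\le\sqrt{\omega_j}$ and $|(\varphi(t),W)|\ge e^{-3\Lambda}$. If $n=0$, take $\theta=t$. Otherwise, put on $[t-ih,t-(i-1)h]$ the function~\eqref{4.1} with $a=a_i$ and $z=z_i$, for $i=1,\dots,n$, and set
$$
f(h,z)=(\varphi(t-nh),b)=\sum_{m\ge0}h^mf_m(z).
$$
Rescale time by~$h$ in the system for $v=\bar u-\PP_N\zeta$ and~$\varphi$. Picard iteration shows that~$f$ is holomorphic and bounded by~$C$ for $|h|\le N^{-8}$ and $|z_i|\le1$. Since $B(\PP_Na_i)=0$, the vector field of this system is affine in~$z_i$ on the $i$-th interval. The coefficient~$f_n$ is a sum of $n$-fold time-ordered integrals, so it is a polynomial of degree at most~$n$. To produce the monomial $z_1\cdots z_n$, each interval must contribute exactly one integration, with the part of the vector field that contains~$z_i$. The coefficient of this monomial is therefore $\pm(\varphi(t),W)$.

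Suppose that $|f|<e^{-5\Lambda}$ for all the values of~$h$ and~$z$ allowed in~\eqref{4.1}. Let $d=\lceil\Lambda/j\rceil\ge n$. The terms of the series with $m>d$ contribute at most $CN^{-22d}\le e^{-5\Lambda}$. The coefficients of a polynomial of degree~$d$ are bounded by~$C^d$ times its maximum on $[\frac12,1]$. Hence $|f_n(z)|\le2C^dN^{30n}e^{-5\Lambda}$ for real $|z_i|\le2^{-j^2}$. Bernstein's inequality in each~$z_i$ now gives
$$
|(\varphi(t),W)|\le2C^d\bigl(n\,2^{j^2}N^{30}\bigr)^ne^{-5\Lambda}=e^{-5\Lambda+o(\Lambda)}.
$$
This contradiction proves~\eqref{4.7}.

\smallskip
{\it Step 2: observing all solutions}. Put $t'=t_j+N^{-7}$ and $\zeta=0$ on $[t',t_{j+1}]$. We parametrise the solutions of~\eqref{4.6} by $\psi=\varphi(t')$. Suppose that we have chosen times $t'=\theta_0\ge\theta_1\ge\dots\ge\theta_m$, fields $b_1,\dots,b_m\in\mathfrak B$, and the modulation on $[\theta_m,t']$. Introduce the quadratic form
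$$
q_m(\psi)=\|\psi\|^2+e^{10\Lambda}\sum_{i=1}^m(\varphi(\theta_i),b_i)^2 .
$$
We stop if
\begin{equation}\label{4.8}
\|\PP_K\varphi(\theta_m)\|\le e^{-2\Lambda}\sqrt{q_m(\psi)}\quad\mbox{for all $\psi\in H_R$}.
\end{equation}
Otherwise, we apply Step~1 to a vector~$\psi$ that violates~\eqref{4.8} and has $q_m(\psi)=1$. This gives $\theta_{m+1}$ and~$b_{m+1}$. The form $q_{m+1}-q_m$ is non-negative and is at least~$1$ at~$\psi$, so $\det q_{m+1}\ge2\det q_m$.

As long as $m\le N^{10}$, we have $t'-\theta_m\le N^{-19}$. Since $\dim H_R\le CN^9$, it follows that
$$
2^m\le\det q_m\le(1+Cme^{10\Lambda})^{CN^9}.
$$
This is false for $m=N^{10}$, so the process stops earlier. We set $\zeta=0$ on $[t_j,\theta_m]$.

\smallskip
{\it Step 3: high frequencies}. For a non-zero solution, consider the Dirichlet quotient $D=\|\nabla\varphi\|^2/\|\varphi\|^2$ (cf.~\cite{BT73}). The right-hand side~$G$ of~\eqref{4.6} satisfies $\|G\|\le C\|\nabla\varphi\|$. Therefore
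$$
-\dot D=\frac{-2\nu\|(\Delta+D)\varphi\|^2-2((\Delta+D)\varphi,G)}{\|\varphi\|^2}\le CD,\qquad
-\frac d{dt}\|\varphi\|^2\le(C-\nu D)\|\varphi\|^2 .
$$
If $D(\theta_m)\le K^2/2$, then $\|\varphi(\theta_m)\|\le2\|\PP_K\varphi(\theta_m)\|$, and we use~\eqref{4.8}. Otherwise, $D\ge cK^2$ on $[\theta_m,t_{j+1}]$. Since $K^2(t_{j+1}-t_j)=\omega_j$, we then have $\|\varphi(\theta_m)\|\le Ce^{-c\omega_j}\|\varphi(t_{j+1})\|$. In both cases,
$$
\|\varphi(t_j)\|\le Ce^{3\Lambda}\Bigl(\sum_{i=1}^m(\varphi(\theta_i),b_i)^2\Bigr)^{1/2}+Ce^{-2\Lambda}\|\varphi(t_{j+1})\| .
$$

\smallskip
{\it Step 4: duality}. By the Hahn--Banach theorem, the last inequality implies that for any~$\rho(t_j)$ there are numbers~$c_i$ with $(\sum c_i^2)^{1/2}\le Ce^{3\Lambda}\|\rho(t_j)\|$ such that the impulses~$c_ib_i$, applied in~\eqref{4.4} at the times~$\theta_i$, give $\|\rho(t_{j+1})\|\le Ce^{-2\Lambda}\|\rho(t_j)\|$. We replace them by the smooth control
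$$
\eta'(t)=\sum_{i=1}^mc_i\,e^{6\Lambda}\chi\bigl(e^{6\Lambda}(t-\theta_i)\bigr)\,b_i .
$$
This changes the final value by at most $CN^6e^{-6\Lambda}\sum|c_i|\le e^{-2\Lambda}\|\rho(t_j)\|$. The control~$\eta'$ satisfies the required bounds, and Proposition~\ref{p4.1} is proved.

\section{Appendix: proof of Lemma~\ref{l1.2}}
For a function~$f$, let $\langle f\rangle_n=\sum_{|\alpha|=n}\|Z^\alpha f\|_3/\alpha!$. We understand the norm of a gradient as the sum of the norms of the three partial derivatives. Then $\aA=\sum_{n\le n_*}r^n\langle v\rangle_n/m_n$. Set
$$
\DD=\sum_{n<n_*}\frac{r^{n+1}}{m_{n+1}}\langle\nabla v\rangle_n,\qquad
\EE=\sum_{n<n_*}\frac{r^{n+1}}{m_{n+1}}\langle\dot v\rangle_n .
$$
Log-convexity gives $m_im_l\le m_{i+l}$ for $i,l\ge0$, and $m_im_l\le m_1m_{i+l-1}$ for $i,l\ge1$.

The space~$H^3$ is an algebra, so the equation and the Leibniz formula yield
$$
\langle\dot v\rangle_n\le\langle F\rangle_n+C\sum_{i=0}^n\langle v\rangle_i\langle\nabla v\rangle_{n-i}.
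$$
Since $\p_p=Z_p+\vartheta\p_t$, we also have $\langle\nabla v\rangle_n\le(n+1)\langle v\rangle_{n+1}+|\vartheta|\langle\dot v\rangle_n$. Summing these inequalities, we obtain
$$
\EE\le r[F]_{r,\vartheta}+C\aA\DD,\qquad\DD\le r\p_r\aA+|\vartheta|\EE .
$$
If $C|\vartheta|\aA\le\frac12$, it follows that
\begin{equation}\label{5.1}
\DD\le2r\p_r\aA+2|\vartheta|r[F]_{r,\vartheta}.
\end{equation}

Apply~$Z^\alpha$ to the equation and take the scalar product with~$Z^\alpha v$ in~$H^3$. We use Kato's inequality $|((v,\nabla)w,w)_{H^3}|\le C\|v\|_3\|w\|_3^2$, valid for divergence-free~$v$ (see~\cite{K72}). This gives
$$
\p_t\langle v\rangle_n\le C\langle v\rangle_0\langle v\rangle_n+C\sum_{i=1}^n\langle v\rangle_i\langle\nabla v\rangle_{n-i}+\langle F\rangle_n .
$$
Hence $\p_t\aA\le C\aA^2+Cm_1r^{-1}\aA\DD+[F]_{r,\vartheta}$. Together with~\eqref{5.1}, this proves~(i).

Next, $\p_\vartheta Z^\alpha v=-\alpha_pZ^{\alpha-e_p}\dot v$, so $|\p_\vartheta\langle v\rangle_n|\le\langle\dot v\rangle_{n-1}$ and $|\p_\vartheta\aA|\le\EE$. If~$F$ vanishes near~$t$, then $\EE\le2C\aA\,r\p_r\aA$, which is~(ii).

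In case~(iii), we have $\DD=r\p_r\aA$, and the viscous term has the favourable sign. The term $(\xi,\nabla)v$ is estimated in the same way as $(v,\nabla)v$, with~$[\xi]_r$ in place of one factor~$\aA$. The term $(v,\nabla)\xi$ contributes at most $C[\nabla\xi]_r\aA$. This completes the proof.

\end{document}
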